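\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newcommand\mc{\mathcal}
\newcommand\mf{\mathfrak}
\newcommand\mb{\mathbb}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hyp}{Hyp}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\trdeg}{trdeg}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}

\title[Strong desingularization by local complete intersections]{A Strong Desingularization Theorem by Local Complete Intersections in Arbitrary Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

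\begin{document}

\begin{abstract}
We prove that an integral quasi-projective scheme over an arbitrary field, or over the ring of integers of a number field, becomes a local complete intersection after a blow-up whose center lies in the non-regular locus. This is the statement of Hironaka's theorem, including the preservation of the regular locus, with ``regular'' weakened to ``quasi-smooth'' in the conclusion and with no restriction on the characteristic or the dimension. We give four applications: regular quasi-projective varieties have local complete intersection compactifications; smooth projective varieties over number fields have flat projective integral models with local complete intersection fibers; ideals on smooth varieties can be principalized by local complete intersections without changing the complement of their zero locus; and a form of Zhao's desingularization and approximation theorems for quasi-smooth derived schemes holds over every field and every Dedekind domain.
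\end{abstract}
\maketitle

\section{Introduction}
\subsection{The main result of this paper}
A scheme of finite type over a field or a Dedekind domain is quasi-smooth, in the sense of derived algebraic geometry, exactly when it is a local complete intersection (lci). Such a scheme has a perfect cotangent complex, an invertible dualizing sheaf and a Gysin map.

Zhao \cite[Theorems B.1 and B.2]{Zhao} showed that a quasi-smooth derived subscheme of a smooth complex variety can be made empty by derived blow-ups, and deduced a formula for its virtual structure sheaf. The geometric input is Hironaka's theorem \cite{Hironaka}, which confines the argument to characteristic $0$. We prove a quasi-smooth form of Hironaka's theorem itself, valid in positive and mixed characteristic.

\begin{theorem}[Desingularization theorem I, Section \ref{sec:regular}]
\label{thm:I}
Let $R$ be a field, or a Dedekind domain of characteristic $0$ with perfect residue fields. Let $X$ be an integral quasi-projective $R$-scheme and $U\subset X$ a non-empty regular open subscheme. Then there is a blow-up $Y\to X$ such that
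\begin{enumerate}
\item its center is disjoint from $U$;
\item $Y$ is a local complete intersection;
\item $Y\setminus U$ is the support of an effective Cartier divisor.
\end{enumerate}
\end{theorem}

One may take $U$ to be the whole regular locus. The scheme $Y$ is an ordinary integral scheme, with no derived or stack structure, and neither $R$ nor the function field is extended. In particular $Y$ is Gorenstein. The control of the center in (1) is the main point, and all our applications depend on it.

\subsection{Assumptions and the general form of the theorem}
Theorem \ref{thm:I} follows from a statement which allows any Dedekind base and also preserves hypersurface singularities.

\begin{assumption}
\label{ass}
The ring $R$ is a field or a Dedekind domain, and $X$ is an integral, flat, quasi-projective $R$-scheme. The open subscheme $U\subset X$ is non-empty and is locally an effective Cartier divisor in a smooth $R$-scheme. (The last condition holds if $U$ is smooth over $R$.)
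\end{assumption}

\begin{theorem}[Desingularization theorem II, Section \ref{sec:general}]
\label{thm:II}
Under Assumption \ref{ass}, there is a blow-up $Y\to X$ with the properties (1)--(3) of Theorem \ref{thm:I}.
\end{theorem}

\subsection{Compactifications, integral models and principalization}
\begin{corollary}[Appendix \ref{sec:A}]
\label{cor}
\leavevmode
\begin{enumerate}
\item Over any field, a regular integral quasi-projective scheme is the complement of an effective Cartier divisor in an integral projective lci scheme.
\item Let $R$ be a Dedekind domain with fraction field $K$. Every smooth connected projective $K$-scheme is the generic fiber of a flat projective $R$-scheme with lci fibers. Such a model is obtained from any given flat projective model by a blow-up away from its smooth locus, and even away from its regular locus if $R$ is as in Theorem \ref{thm:I}.
\item Let $S$ be a smooth integral quasi-projective scheme over a field or a Dedekind domain, and $\mc I\subset\mc O_S$ a non-zero ideal. There is a blow-up $S'\to S$ with center supported in $V(\mc I)$ such that $S'$ is lci and $\mc I\mc O_{S'}$ is invertible.
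\end{enumerate}
\end{corollary}

\subsection{Desingularization of quasi-smooth derived schemes}
For a quasi-smooth derived scheme $X$ we write $[\mc O_X]=\sum(-1)^i[\pi_i\mc O_X]\in G_0(\pi_0X)$.

\begin{theorem}[Appendix \ref{sec:B}]
\label{thm:derived}
Let $S$ be as in Corollary \ref{cor}(3), and let $X\to S$ be a quasi-smooth closed embedding of derived schemes of constant virtual codimension $r$. Embed $X$ in $S\times\mb A^1$ through $S\times\{0\}$. There is a blow-up $S'\to S\times\mb A^1$ with center supported in $X$ and with $S'$ lci, such that the derived pull-back $X'$ of $X$ to $S'$ and its truncation $E=\pi_0X'$ have the following properties.
\begin{enumerate}
\item $E$ is a classical lci scheme, and the map $p:E\to\pi_0X$ is projective.
\item The conormal complex $C_{E/X'}$ is $Q[1]$ for a vector bundle $Q$ of rank $r$, and the derived blow-up of $X'$ along $E$ is empty.
\item $[\mc O_X]=p_*\sum_{i=0}^r(-1)^i[\wedge^iQ]$ in $G_0(\pi_0X)$.
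\end{enumerate}
\end{theorem}

The formula in (3) has the shape of the approximation formula of \cite[Theorem B.2]{Zhao}, with one term, the complex $Q[1]$, and an lci scheme in place of a smooth one.

\subsection{Earlier work}
In positive and mixed characteristic, resolution of singularities is established in dimension at most $3$ by Cossart--Piltant \cite{CP}. Perry--Schreieder \cite{PS} report on resolution in large characteristic. There are also the recent announcements \cite{Hu,Tian}, which we have not verified and do not use.

Two substitutes are established in all dimensions. De Jong's alterations \cite{dJ} are regular, but they change the function field and the regular locus. This is the obstacle met in Annala's study of quasi-smooth schemes up to cobordism \cite{Annala}, where the characteristic has to be inverted. The other substitute is Macaulayfication. It was initiated by Faltings \cite{Faltings} and obtained in birational form by Kawasaki \cite{Kawasaki}. \v{C}esnavi\v{c}ius \cite{Ces} proved the form which preserves the Cohen--Macaulay locus, and MacBrough \cite{MacBrough} has recently constructed normal Macaulayfications.

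The closest statements to ours are those of \cite{Ces}, which contains the Cohen--Macaulay analogues of the three parts of Corollary \ref{cor}. That paper treats more general schemes and preserves a larger open set. We obtain the much stronger lci property, by an unrelated method. On the local side, Popescu \cite{Popescu} wrote large classes of valuation rings as filtered colimits of complete intersections, and suggested that desingularization might have a complete intersection version.

\subsection{The idea of the proof}
Let $\pi$ be an equation of the boundary $X\setminus U$. There are three steps.

First we modify an ambient affine space. We close a finite set of polynomials under Euclidean division and use the resulting polynomials as new coordinates. For every weight, suitably chosen division identities have initial forms which make a regular sequence, so toric modifications are lci. To leave the locus $\pi\neq0$ unchanged, each new coordinate $g$ is compared with the others only down to the size $\pi^{M_g}$, for a rapidly increasing sequence $M_g$.

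A given subvariety is usually not transverse to this modification. In the second step we move it by $t_i\mapsto t_i+\pi^{\alpha_i}u_i$, where the $u_i$ are new variables. The total space becomes flat over the modification with hypersurface fibers, so it is lci.

Finally we remove the variables $u_i$. For general exponents $\alpha_i$, the fiber dimensions of the modification are invariant under scaling the $u_i$. Hence we may substitute for the $u_i$ any sections which meet certain closed sets properly. Such sections exist even over finite fields and over $\mb Z$.

Several ingredients have classical sources. Closure under division is the device of Cohen and Collins in quantifier elimination \cite{Cohen,Collins}, and our keys imitate MacLane's key polynomials \cite{MacLane}. Re-embedding followed by one toric morphism is Teissier's approach to resolution \cite{Teissier}, and the use of initial forms to study closures in toric varieties is that of Tevelev \cite{Tevelev}; see also \cite{LQ}. Flattening by a Hilbert scheme is standard, cf.\ \cite{RG}. The estimate in Lemma \ref{lem:fibers} is of the kind used in N\'eron's smoothening \cite{BLR}, and the perturbation is in the spirit of Kleiman's general translates \cite{Kleiman}.

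\subsection{A conjecture}
Our construction is not functorial, it uses an ample line bundle, and we do not show that $Y$ is normal. The following would be a consequence of resolution of singularities, and is not proved here.

\begin{conjecture}
Theorem \ref{thm:I} holds for every integral Noetherian quasi-excellent scheme, and $Y$ can be chosen normal.
\end{conjecture}

\subsection{Organization of the paper}
Section \ref{sec:2} collects preliminaries. Sections \ref{sec:3} and \ref{sec:4} construct the modification of affine space, Section \ref{sec:5} studies the perturbation, and Section \ref{sec:6} proves Theorems \ref{thm:I} and \ref{thm:II}. The applications are in the appendices.

\section{Notations and Local Complete Intersections}
\label{sec:2}
From now on $R$ is a field or a Dedekind domain. Unless otherwise indicated, schemes are of finite type over $R$ and products are taken over $R$.

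\subsection{Dimension}
For a point $x$ of a scheme $X$ lying over a prime $\mf p\subset R$, put
$$\delta(x)=\dim(R/\mf p)+\trdeg(\kappa(x)/\kappa(\mf p)).$$
For a subset $Z\subset X$ we define $\dim Z=\sup_{x\in Z}\delta(x)$, so $\dim Z<0$ means that $Z$ is empty. Over a field this is the usual dimension. As $R$ is universally catenary, $\dim\mc O_{X,x}=\dim X-\delta(x)$ when $X$ is integral \cite[Tag 02JW]{Stacks}. Fibers of morphisms are given their usual dimension. If all fibers of $f$ over $Z$ have dimension at most (resp.\ at least) $j$, then $\dim f^{-1}(Z)$ is at most (resp.\ at least) $\dim Z+j$.

\subsection{Local complete intersections}
A scheme is lci if its local rings are complete intersections. We use the following standard facts \cite{Stacks}. An lci scheme is Cohen--Macaulay. A scheme which is flat with lci fibers over an lci scheme is lci. The lci property descends along smooth surjections, and for schemes over a field it is invariant under field extension.

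\begin{lemma}
\label{lem:regseq}
Let $F_1,\dots,F_a,z_1,\dots,z_s$ be functions on an integral lci scheme $P$, with $\dim V(F,z)\leq\dim P-a-s$. At every point of $V(F,z)$, the local ring of $V(F)$ is a complete intersection in which each $z_i$ is a nonzerodivisor.
\end{lemma}
\begin{proof}
In the local ring of $P$, which is Cohen--Macaulay, these $a+s$ functions generate an ideal of height $a+s$. So they form a regular sequence in any order.
\end{proof}

Let $X$ be integral and flat over $R$, of relative dimension $d$. We define the open subset
$$\Hyp(X)=\{x\in X:\ \dim_{\kappa(x)}\Omega_{X/R}\otimes\kappa(x)\leq d+1\}.$$
Near a point of $\Hyp(X)$, the scheme $X$ embeds in a smooth $R$-scheme of relative dimension $d+1$. It is a prime divisor there, hence a Cartier divisor. So $\Hyp(X)$ is lci, and the last condition of Assumption \ref{ass} says that $U\subset\Hyp(X)$. If $X'\to X$ is smooth and $X'$ is integral, then $\Hyp(X')$ contains the preimage of $\Hyp(X)$.

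\subsection{Blow-ups}
A composition of blow-ups with centers disjoint from an open set $U$ is again such a blow-up \cite[Tag 080L]{Stacks}. We will also use the following description of strict transforms. Let $T\to P$ be the blow-up of an ideal $\mf a$ which contains a power of a function $\pi$. Let $f:P'\to P$ be a morphism, with $P'$ integral and $\pi$ not identically zero on $P'$. Then the blow-up of $P'$ in $f^{-1}\mf a$ is the schematic closure of $P'[1/\pi]$ in $P'\times_PT$.

\subsection{Sections in general position}
The next lemma is an elementary avoidance statement; see \cite{GLL} for much more general ones.

\begin{lemma}
\label{lem:general}
Let $X$ be projective over $R$ with an ample line bundle $\mc O(1)$. Let $Z_1,\dots,Z_a$ be closed subsets and $N_1,\dots,N_b$ line bundles. There are an integer $d$ and sections $\sigma_i\in H^0(X,N_i(d))$ such that
$$\dim\big(Z_l\cap V(\sigma_i:i\in I)\big)\leq\dim Z_l-|I|$$
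for every $l$ and every $I\subset\{1,\dots,b\}$.
\end{lemma}
\begin{proof}
Call a finite family of sections of line bundles general if it satisfies these inequalities. Given a general family, pick a closed point on each irreducible component of each set $Z_l\cap V(\sigma_i:i\in I)$. For any line bundle $N$ and all large $d$, Serre vanishing gives a section of $N(d)$ which vanishes at none of these points. Adding it to the family keeps the family general.

We can therefore choose, one after another, sections $\sigma_i^0$ of $N_i(d_i)$, $\sigma'_i$ of $\mc O(d'_i)$ and $\sigma''_i$ of $\mc O(d''_i)$ which together are general, with $d'_i$ and $d''_i$ positive and coprime. For large $d$ write $d-d_i=k'_id'_i+k''_id''_i$ with $k'_i,k''_i\geq0$, and put $\sigma_i=\sigma_i^0(\sigma'_i)^{k'_i}(\sigma''_i)^{k''_i}$. The zero set of $\sigma_i$ lies in the union of the zero sets of its three factors, so the family $(\sigma_i)$ is general.
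\end{proof}

\section{Euclidean Division and Initial Forms}
\label{sec:3}
In Sections \ref{sec:3}--\ref{sec:5} we fix a split torus $H$ acting diagonally on
$$\mb A^{1+n}=\Spec R[t_0,t_1,\dots,t_n],\qquad \pi:=t_0,\quad n\geq1.$$
The word ``homogeneous'' refers to the grading by characters of $H$.

\subsection{Division systems}
The \emph{level} of a non-constant polynomial is the largest $\ell$ such that $t_\ell$ occurs in it. Its \emph{rank} is the pair $(\ell,m)$, where $m$ is its degree in $t_\ell$. Ranks are ordered lexicographically, and constants have the lowest rank.

We will form a finite list of non-zero homogeneous polynomials. Its members are called \emph{entries}. The same polynomial may occur several times, and its occurrences count as different entries.

\begin{definition}
\label{def:system}
Let $\mc P$ be a finite family of non-zero homogeneous polynomials. A \emph{division system} $\Sigma$ for $\mc P$ is a list obtained as follows. Start with the \emph{coordinate entries} $t_0,\dots,t_n$, followed by a new entry for each member of $\mc P$. Then go through the ranks of the non-constant entries in decreasing order. For each entry $g$ of the current rank $(\ell,m)$, do the following.
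\begin{enumerate}
\item If $g$ is not a coordinate entry, write
\begin{equation}
\label{eq:lead}
g=a_gt_\ell^m+g',\qquad a_g\in R[t_0,\dots,t_{\ell-1}],\quad \deg_{t_\ell}g'<m.
\end{equation}
Append $a_g$ as a new entry, and also $g'$ if it is non-zero.
\item For each non-coordinate entry $h\neq g$ of level $\ell$ and rank at least $(\ell,m)$, choose an identity
\begin{equation}
\label{eq:expand}
a_g^{\,d}\,h=\sum_i r_i\,g^i,\qquad \deg_{t_\ell}r_i<m,
\end{equation}
with $d\geq0$ and homogeneous $r_i\in R[t_0,\dots,t_\ell]$. Append the non-zero $r_i$ as new entries. If $g$ is a coordinate entry, we take $d=0$ and omit the factor $a_g^{\,d}$.
\end{enumerate}
At the end append one more entry $\varpi\in R\setminus\{0\}$, chosen so that every constant entry is, locally on $\Spec R$, a unit times a power of $\varpi$.
\end{definition}

This procedure can be carried out. For \eqref{eq:expand}, invert $a_g$, take the $g$-adic expansion of $h$ and clear denominators. The coefficients are homogeneous because the expansion is unique. Treating one rank creates finitely many entries, all of lower rank. Since ranks are well ordered, the process stops. For $\varpi$ take an element which is a uniformizer at each of the finitely many primes dividing a constant entry, and take $\varpi=1$ if there are none.

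\subsection{Bounds and weights}
Let $\mb A^\Sigma=\Spec R[x_g:g\in\Sigma]$. Let $\Gamma\cong\mb A^{1+n}$ be the closed subscheme given by $x_g=g(x_{t_0},\dots,x_{t_n})$. As an index, $\pi$ always denotes the coordinate entry $t_0$.

\begin{definition}
Let $d_{\max}\geq0$ be an upper bound for the exponents $d$ in \eqref{eq:expand}. Positive integers $M_g$, for $g\in\Sigma\setminus\{\pi\}$, are \emph{admissible bounds} if $M_g>(d_{\max}+1)M_h$ whenever $g$ was appended after $h$.

A \emph{weight} is a vector $w\in\mb Q^\Sigma$ with $w_\pi=1$ and $0\leq w_g\leq M_g$ for $g\neq\pi$. An entry $g\neq\pi$ is \emph{capped} if $w_g=M_g$. All other entries, including $\pi$, are \emph{uncapped}. We write $\mb A^\Sigma_w\subset\mb A^\Sigma$ for the open set where $x_g\neq0$ for all uncapped $g$.
\end{definition}

Admissible bounds exist and can all be taken arbitrarily large. We write $w(m)$ for the weight of a monomial $m$ in the $x_g$, and $\ini_wF$ for the sum of the terms of least weight of a polynomial $F$. Coefficients in $R$ have weight $0$.

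\begin{proposition}
\label{prop:initial}
There is a finite set $\mc M_0$ of monomials, depending only on the division system, with the following property. Fix admissible bounds and a weight $w$. Then, locally on $\Spec R$, there are linear combinations $F_h$ of monomials in $\mc M_0$, one for each non-coordinate entry $h$, such that
\begin{enumerate}
\item the $F_h$ generate the ideal of $\Gamma\cap\mb A^\Sigma_w$ in $\mb A^\Sigma_w$;
\item the common zero locus $Z\subset\mb A^\Sigma_w$ of the $\ini_wF_h$ satisfies $\dim Z\leq\dim\Gamma$.
\end{enumerate}
\end{proposition}
\begin{proof}
Reorder $\Sigma$ by increasing rank, with $\varpi$ first, and with the coordinate entry $t_\ell$ first among the entries of level $\ell$. In this proof ``earlier'' refers to this order. Each $F_h$ will be taken from a finite list which is independent of the bounds and of $w$; this gives $\mc M_0$. It will vanish on $\Gamma$ and have the form
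$$F_h=\varepsilon_hx_h-G_h,$$
where $\varepsilon_h$ is a monomial in earlier uncapped variables and $G_h$ is a polynomial in earlier variables. Since $\varepsilon_h$ is a unit on $\mb A^\Sigma_w$, (1) then follows by induction on $h$. We call $h$ \emph{determined} if $\varepsilon_hx_h$ is a term of $\ini_wF_h$. In this case $x_h$ is, on $Z$, a function of the earlier variables.

\emph{Constant entries.} Put $F_\varpi=x_\varpi-\varpi$. Fix a finite open cover of $\Spec R$ such that, on each member, every other constant entry is $c=\epsilon\varpi^k$ with $\epsilon$ a unit. Put $F_c=x_c-\epsilon x_\varpi^k$. If $c$ is not determined, then $kw_\varpi<w_c\leq M_c<M_\varpi$. So $k=0$ or $\varpi$ is uncapped, and $\ini_wF_c$ is a unit on $\mb A^\Sigma_w$.

\emph{Entries of level $\ell$.} We go through these in order, and keep track of an entry $g$ called the current \emph{key}. Initially $g=t_\ell$. Every later key will have $a_g$ uncapped. Let $h$ be the next entry, of rank $(\ell,m)$.

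If $a_h$ is capped, we use \eqref{eq:lead} and put
$$F_h=x_h-x_{a_h}x_{t_\ell}^m-x_{h'},$$
where the last term is omitted if $h'=0$. The middle term has weight at least $M_{a_h}>M_h\geq w_h$, so it does not occur in $\ini_wF_h$. If $h$ is not determined, then $w_{h'}<w_h\leq M_h<M_{h'}$, and $\ini_wF_h=-x_{h'}$ is a unit. In this case the key does not change.

If $a_h$ is uncapped, we use the identity \eqref{eq:expand} for the current key $g$ and put
$$F_h=x_{a_g}^{\,d}\,x_h-\sum_{r_i\neq0}x_{r_i}x_g^i.$$
The first term has weight at most $dM_{a_g}+M_h$, which is less than every $M_{r_i}$. So no term with $r_i$ capped occurs in $\ini_wF_h$. If $h$ is determined, the key does not change. Otherwise
\begin{equation}
\label{eq:key}
\ini_wF_h=-\sum_{i\in I}x_{r_i}x_g^i,
\end{equation}
where $I\neq\emptyset$ and the $r_i$ with $i\in I$ are uncapped and earlier than $g$. We then make $h$ the new key.

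\emph{The dimension of $Z$.} If some $\ini_wF_h$ is a unit, then $Z$ is empty. Otherwise every entry except $\varpi$ is determined or is a key. The constant variables are functions of $x_\varpi$, and $\ini_wF_\varpi$ is a non-zero element of $R[x_\varpi]$. So the image of $Z$ in the space of the constant variables has dimension at most $\dim R$.

As $\dim\Gamma=\dim R+n+1$, it remains to show that each level adds at most $1$ to the dimension. Fix values, in an algebraically closed field over $R$, of the variables earlier than $t_\ell$. Let $g_1=t_\ell,g_2,\dots,g_k$ be the successive keys of level $\ell$. We claim that the variables earlier than $g_j$ take only finitely many values on $Z$. This is clear for $j=1$. Suppose that it holds for some $j<k$. By \eqref{eq:key} with $h=g_{j+1}$, the variable $x_{g_j}$ is a root of one of finitely many non-zero polynomials. So it takes finitely many values, and so do the variables between $g_j$ and $g_{j+1}$, which are determined. This proves the claim. The variables of level $\ell$ after $g_k$ are also determined. Hence the variables of level $\ell$ vary in a finite union of sets parametrized by $x_{g_k}$.
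\end{proof}

\section{A Quasi-smooth Modification of Affine Space}
\label{sec:4}
Fix a division system, admissible bounds, and a finite set of monomials $\mc M\supset\mc M_0$. We regard monomials as linear functions on $\mb R^\Sigma$, and refer to \cite{CLS} for toric geometry.

\subsection{The toric modification}
Consider the cone over a box
$$C=\{w\in\mb R^\Sigma:\ 0\leq w_g\leq M_gw_\pi\text{ for all }g\neq\pi\}.$$
Subdivide it by the hyperplanes $m=m'$ for $m,m'\in\mc M$, and then make it regular by star subdivisions \cite[Theorem 11.1.9]{CLS}. We obtain a regular projective subdivision $\Delta$ of $C$ such that, on each cone, any two members of $\mc M$ satisfy $m\leq m'$ or $m'\leq m$.

For a non-zero cone $\tau\in\Delta$ put
$$J(\tau)=\{g\neq\pi:\ w_g=M_gw_\pi\text{ on }\tau\},\qquad \widehat\tau=\tau+\mb R_{\geq0}^{J(\tau)}.$$
Whenever $\tau$ is given, $w$ will denote a rational point of its relative interior with $w_\pi=1$. This is a weight whose capped entries are exactly those in $J(\tau)$.

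\begin{lemma}
\label{lem:toric}
\leavevmode
\begin{enumerate}
\item The cones $\widehat\tau$ and their faces form a regular subdivision of $\mb R^\Sigma_{\geq0}$. The associated toric morphism $\mc T\to\mb A^\Sigma$ is the blow-up of a monomial ideal containing a power of $x_\pi$.
\item The chart of $\widehat\tau$ is a product $\mc U_\tau=\Spec R[z_1,\dots,z_s]\times O_\tau$, where $s=\dim\tau$ and $O_\tau=V(z_1,\dots,z_s)$ is stable under the torus. The function $x_\pi$ is a unit times a monomial involving every $z_i$, and $\mc U_\tau[1/x_\pi]=\mb A^\Sigma_w$. The sets $O_\tau$ cover $V(x_\pi)\subset\mc T$.
\item Let $m,m'\in\mc M$ with $w(m)\leq w(m')$, and suppose that $m$ involves only uncapped variables. Then $m'/m$ is regular on $\mc U_\tau$, and it vanishes on $O_\tau$ if $w(m)<w(m')$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $J\subset\Sigma\setminus\{\pi\}$ let $C_J$ be the face of $C$ on which $w_g=M_gw_\pi$ for all $g\in J$. The lattice $\mb Z^\Sigma$ is the direct sum of $\mb Z^J$ and the lattice of integral points in the span of $C_J$. So the cones $\widehat\tau$ are regular.

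Define $\rho:\mb R^\Sigma_{\geq0}\to C$ by $\rho(w)_\pi=w_\pi$ and $\rho(w)_g=\min(w_g,M_gw_\pi)$. The cones $C_J+\mb R^J_{\geq0}$ cover the orthant, and on each of them $\rho$ is the projection to $C_J$. Choose integral linear forms $\psi_i$ such that the maximal domains of linearity of $\psi=\min_i\psi_i$ on $C$ are the maximal cones of $\Delta$. After adding a common linear form, all coefficients of the $\psi_i$ are positive. Then
$$\psi\circ\rho=\min_{i,J}\psi_{i,J},$$
where $\psi_{i,J}$ is obtained from $\psi_i$ by substituting $M_gw_\pi$ for $w_g$ when $g\in J$. The form $\psi_{i,J}$ involves exactly the variables outside $J$. Therefore the maximal domains of linearity of $\psi\circ\rho$ are the cones $\tau+\mb R^J_{\geq0}=\widehat\tau$, where $J$ is arbitrary and $\tau$ is a maximal cone of the subdivision of $C_J$. Every other cone $\widehat\tau$ is a face of one of these.

So our cones form the normal fan of the monomial ideal with exponents $\psi_{i,J}$. This ideal contains a power of $x_\pi$, as one sees from $J=\Sigma\setminus\{\pi\}$. The scheme $\mc T$ is its normalized blow-up, which is the blow-up of the integral closure of a large power of it. This proves (1).

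For (2), let $J=J(\tau)$ and let $v_1,\dots,v_s$ be the primitive generators of $\tau$. Extend them to a basis of the lattice of $C_J$, and let $z_1,\dots,z_s,\chi_1,\chi_2,\dots$ be the dual basis of Laurent monomials in the $x_g$ with $g\notin J$. The coordinates of $\mc U_\tau$ are the $z_i$, the units $\chi_i$, and the functions $x_g/x_\pi^{M_g}$ for $g\in J$. Each $v_i$ has positive $\pi$-coordinate. This gives the assertions on $\mc U_\tau$. A cone of the fan which is not contained in $w_\pi=0$ has the form $\tau+\mb R^{J'}_{\geq0}$ with $\tau\neq0$ and $J'\subset J(\tau)$, and its orbit lies in $O_\tau$.

In (3), the linear function $m'-m$ has constant sign on $\tau$ and is non-negative at the interior point $w$. So it is non-negative on $\tau$. It is also non-negative on $\mb R^{J}_{\geq0}$, hence on $\widehat\tau$. If it is positive at $w$, then some $z_i$ divides $m'/m$.
\end{proof}

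\subsection{The structure theorem}
Let $T$ be the schematic closure of $\Gamma[1/\pi]$ in $\mc T$, and put $T_\tau=T\cap O_\tau$. By Lemma \ref{lem:toric}(1), the morphism $T\to\Gamma=\mb A^{1+n}$ is the blow-up of an ideal $\mf a$ generated by products of entries. The ideal $\mf a$ is homogeneous and contains a power of $\pi$.

\begin{theorem}
\label{thm:ambient}
The scheme $T$ is lci. Moreover, let $\lambda\in\mb Z^\Sigma$ satisfy $\lambda(m)=\lambda(m')$ for all $m,m'\in\mc M_0$ with $w(m)=w(m')$. Then the one-parameter subgroup $\lambda$ of the torus of $\mc T$ preserves $T_\tau$.
\end{theorem}
\begin{proof}
The assertions are local on $\Spec R$. Take the $F_h$ of Proposition \ref{prop:initial} for $w$, and let $a$ be their number. On $\mc U_\tau$, a monomial $m$ is the product of $z^{\nu(m)}$ and a function pulled back from $O_\tau$, where $\nu(m)_i=m(v_i)$. The vectors $\nu(m)$ with $m\in\mc M$ are totally ordered componentwise, and $w$ is a positive combination of the $v_i$. So the monomials of least weight in $F_h$ are those for which $\nu(m)$ takes its least value $\nu_h$. It follows that $\widetilde F_h=z^{-\nu_h}F_h$ is regular on $\mc U_\tau$ and that
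\begin{equation}
\label{eq:restrict}
\widetilde F_h|_{O_\tau}=z^{-\nu_h}\ini_wF_h.
\end{equation}
Under $\mb A^\Sigma_w=\mb G_m^s\times O_\tau$, the scheme $Z$ of Proposition \ref{prop:initial} is thus $\mb G_m^s\times V(\widetilde F,z)$. Hence
$$\dim V(\widetilde F,z)\leq\dim\Gamma-s=\dim\mc U_\tau-a-s.$$
By Lemma \ref{lem:regseq}, the local rings of $V(\widetilde F)$ at points of $O_\tau$ are complete intersections without $x_\pi$-torsion. Since $V(\widetilde F)[1/x_\pi]=\Gamma\cap\mb A^\Sigma_w$, the schemes $V(\widetilde F)$ and $T$ agree near $O_\tau$. So $T$ is lci along $T_\tau$. The $T_\tau$ cover $V(\pi)\subset T$, and $T[1/\pi]$ is smooth over $R$, so $T$ is lci.

Finally, $T_\tau$ is cut out in $O_\tau$ by the functions \eqref{eq:restrict}, and these are eigenfunctions of $\lambda$.
\end{proof}

\section{The Universal Perturbation}
\label{sec:5}
\begin{assumption}
\label{ass:V}
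The torus $H$ has a one-parameter subgroup for which $\pi$ has weight $1$. The closed subscheme $V\subset\mb A^{1+n}$ is $H$-stable, integral, flat over $R$, of codimension $c\geq1$, and not contained in $V(\pi)$. The open subscheme $V^\circ\subset V$ satisfies $V^\circ[1/\pi]\subset\Hyp(V)$.
\end{assumption}

For $\alpha\in\mb Z_{>0}^n$ write $\pi^\alpha u=(\pi^{\alpha_1}u_1,\dots,\pi^{\alpha_n}u_n)$, and define
$$\mu:V\times\mb A^n\to\mb A^{1+n},\qquad ((\pi,\xi),u)\mapsto(\pi,\xi+\pi^\alpha u).$$

\begin{theorem}
\label{thm:perturb}
Under Assumption \ref{ass:V}, there are $\alpha\in\mb Z^n_{>0}$ and a homogeneous ideal $\mf a\subset R[\pi,t_1,\dots,t_n]$ containing a power of $\pi$, such that the blow-up $W$ of $V\times\mb A^n$ in $\mu^{-1}\mf a$ has the following properties.
\begin{enumerate}
\item The preimage of $V^\circ\times\mb A^n$ in $W$ is lci.
\item Let $k$ be an algebraically closed field over $R$, let $v\in V(k)$ with $\pi(v)=0$, and let $u\in k^n$. The dimension of the fiber $W_{v,u}$ depends only on $v$ and on the set $\{i:u_i=0\}$.
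\end{enumerate}
\end{theorem}

The proof occupies this section.

\subsection{The Hilbert point}
Write $t=(t_1,\dots,t_n)$, and consider the family
$$\mc V=\{(\pi,t,b):\ (\pi,t-b)\in V\}\subset\mb A^{1+n}[1/\pi]\times\mb A^n.$$
The one-parameter subgroup in Assumption \ref{ass:V} identifies $V[1/\pi]$ with $\mb G_m\times V_1$, where $V_1=V\cap\{\pi=1\}\subset\mb A^n$. So $\mc V$ is the image of the constant family $V_1$ under a family of affine-linear automorphisms. The closure of $V_1$ in $\mb P^n$ is flat over $R$, being torsion free. Hence the closure of $\mc V$ in $\mb A^{1+n}[1/\pi]\times\mb P^n$ is flat over $\mb A^{1+n}[1/\pi]$. It defines a morphism
$$\phi:\mb A^{1+n}[1/\pi]\to\mc H\subset\mb P^N.$$
Here $\mc H$ is the Hilbert scheme of $\mb P^n$ for the relevant Hilbert polynomial, embedded as a closed subscheme of a Grassmannian and then by Pl\"ucker coordinates \cite{Nitsure}.

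The torus $G=\mb G_m^n$ scales the coordinates of $\mb A^n$ and so acts on $\mc H$. This action extends to a diagonal action on $\mb P^N$, which we write as
$$g\cdot[y_\beta]_\beta=[g^{-\omega_\beta}y_\beta]_\beta.$$
After a common shift we may assume that $\omega_\beta\in\mb Z^n_{\geq0}$.

The morphism $\phi$ is given by a direct summand of rank one of $R[\pi^{\pm1},t]^{N+1}$. This submodule is graded, since $H$ acts on $\mb A^n$ through $G$ and $\phi$ is $H$-equivariant. Choose finitely many homogeneous generators $(p_{\beta\nu})_\beta$, indexed by $\nu$, with $p_{\beta\nu}\in R[\pi,t]$. Let $\mc P$ be the family of the non-zero $p_{\beta\nu}$. It generates the unit ideal after inverting $\pi$.

Let $f_1,f_2,\dots$ be generators of the ideal of $V$. Let $\mf j$ be the ideal generated by the $f_i$ and by the minors of size $c-1$ of the matrix $(\partial f_i/\partial t_j)_{j\geq1}$. At a point of $V^\circ[1/\pi]$, the fiber of $\Omega_{V/R}$ has dimension at most $n+2-c$. The form $d\pi$ is non-zero in this fiber, because $V[1/\pi]=\mb G_m\times V_1$. So the matrix has rank at least $c-1$ there, and $V(\mf j)\cap V^\circ$ is contained in $V(\pi)$ as a set. We can therefore fix $e\geq1$ with
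\begin{equation}
\label{eq:e}
\pi^e\in(\mc P),\qquad \pi^e\in\mf j\,\mc O_{\mb A^{1+n},v}\quad\text{for all }v\in V^\circ.
\end{equation}

\subsection{The choice of the exponents and the bounds}
The order of the following choices matters.

First choose a division system $\Sigma$ for $\mc P$, and let $\mc M_0$ be as in Proposition \ref{prop:initial}. Write $x_{\beta\nu}$ for the variable of the entry $p_{\beta\nu}\in\mc P$. Let $\mc E$ be the following finite set of linear equations in $(\lambda,\gamma)\in\mb Q^\Sigma\times\mb Q^n$:
\begin{align}
\label{eq:E1}
\lambda(m)&=\lambda(m') &&(m,m'\in\mc M_0),\\
\label{eq:E2}
\lambda(x_{t_i})&=0 &&(1\leq i\leq n),\\
\label{eq:E3}
\lambda(x_{\beta\nu})+\langle\omega_\beta,\gamma\rangle&=\lambda(x_{\beta'\nu})+\langle\omega_{\beta'},\gamma\rangle &&(p_{\beta\nu},p_{\beta'\nu}\neq0).
\end{align}

Next choose $\alpha\in\mb Z_{>0}^n$, with least and greatest coordinates $\alpha_-$ and $\alpha_+$, such that:
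\begin{enumerate}
\item[(A)] $2\alpha_->\alpha_++e$, and hence $\alpha_->e$;
\item[(B)] if $\Lambda$ is the solution space of a subset of $\mc E$, and the image of $\Lambda$ under $(\lambda,\gamma)\mapsto(\lambda_\pi,\gamma)$ contains $(1,\alpha)$, then this image is all of $\mb Q^{1+n}$.
\end{enumerate}
This is possible. Condition (B) holds outside finitely many affine hyperplanes, while the solutions of (A) include integer cubes of arbitrarily large size.

Finally choose admissible bounds which all exceed $e+\max_\beta\langle\omega_\beta,\alpha\rangle$. Put
$$m_{\beta\nu}=x_\pi^{\langle\omega_\beta,\alpha\rangle}x_{\beta\nu},\qquad \mc M=\mc M_0\cup\{x_\pi^e\}\cup\{x_{\beta\nu},\,m_{\beta\nu}:\ p_{\beta\nu}\neq0\},$$
and set $m_{\beta\nu}=0$ if $p_{\beta\nu}=0$. Let $T$ and $\mf a$ be given by Section \ref{sec:4}.

We identify $(V\times\mb A^n)\times_{\mb A^{1+n}}T$ with the closed subscheme of $T\times\mb A^n$ on which $(\pi,t-\pi^\alpha u)\in V$. Then $W$ is the schematic closure of its part over $\pi\neq0$. That part is the affine part of the family classified by
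$$\phi_\alpha=\pi^{-\alpha}\cdot\phi:\ T[1/\pi]\to\mc H.$$
We write $W_y\subset\mb A^n$ for the fiber of $W$ over a point $y$ of $T$.

\subsection{Flatness}
\begin{lemma}
\label{lem:flat}
The morphism $\phi_\alpha$ extends to $T\to\mc H$, and $W$ is the intersection of the corresponding family with $T\times\mb A^n$. In particular $W$ is flat over $T$. If $T_\tau\neq\emptyset$ and $m_{\beta_0\nu_0}$ has the least weight among the non-zero $m_{\beta\nu}$, then
\begin{equation}
\label{eq:phi}
\phi_\alpha=[m_{\beta\nu_0}/m_{\beta_0\nu_0}]_\beta\quad\text{on }T\cap\mc U_\tau.
\end{equation}
\end{lemma}
\begin{proof}
Let $y\in T_\tau$. Suppose that all $x_{\beta\nu}$ have weight greater than $e$. By Lemma \ref{lem:toric}(3), every $p_{\beta\nu}$ lies in $\pi^e\mf m_y\subset\mc O_{T,y}$. By \eqref{eq:e} so does $\pi^e$, which is impossible as $T$ is integral. Hence
$$w(x_{\beta_0\nu_0})\leq w(m_{\beta_0\nu_0})\leq e+\max_\beta\langle\omega_\beta,\alpha\rangle,$$
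and the entry $p_{\beta_0\nu_0}$ is uncapped. By Lemma \ref{lem:toric}(3) the quotients in \eqref{eq:phi} are regular on $\mc U_\tau$. They define a morphism to $\mb P^N$ which agrees with $\phi_\alpha$ at the generic point of $T$. Thus $\phi_\alpha$ extends to $T$, and the extension factors through the closed subscheme $\mc H$. The resulting family is flat over $T$, so it has no $\pi$-torsion. It is therefore the schematic closure of its part over $\pi\neq0$.
\end{proof}

\subsection{The fibers over $T$}
\begin{lemma}
\label{lem:fibers}
Let $y\in T$ be a point with $\pi(y)=0$ whose image in $\mb A^{1+n}$ lies in $V^\circ$. Then $W_y$ is lci.
\end{lemma}
\begin{proof}
We may assume that $W_y\neq\emptyset$. Choose a discrete valuation ring $B$ of the function field of $T$ which dominates $\mc O_{T,y}$ \cite[Tag 00PH]{Stacks}, and normalize its valuation by $\val(\pi)=1$. Let $W_B\subset\mb A^n_B$ be the base change of $W$, with ideal $\mf i\subset B[u]$. It is flat over $B$, and its generic fiber is the generic fiber of $W\to T$. So $\mf i$ is a prime ideal of height $c$. It suffices to show that the special fiber of $W_B$ is lci. We will use the following observation.
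\begin{enumerate}
\item[($*$)] For a non-zero $F\in\mf i$, the constant term $F(0)$ cannot have smaller valuation than all the other coefficients.
\end{enumerate}
Indeed, otherwise $F/F(0)$ would lie in $\mf i$ by flatness and would reduce to $1$. The special fiber would then be empty.

The ideal $\mf i$ contains the polynomials
\begin{equation}
\label{eq:taylor}
f_i(\pi,t-\pi^\alpha u)=f_i(\pi,t)-\sum_{j=1}^n\frac{\partial f_i}{\partial t_j}(\pi,t)\,\pi^{\alpha_j}u_j+\pi^{2\alpha_-}q_i(u),
\end{equation}
where $q_i\in(u)^2B[u]$. By ($*$) we have $\val f_i(\pi,t)\geq\alpha_->e$ for all $i$. By \eqref{eq:e}, some minor of size $c-1$ of the Jacobian matrix then has valuation at most $e$. Say that it comes from $f_1,\dots,f_{c-1}$.

The linear parts of \eqref{eq:taylor} for $i<c$ form a matrix $B^n\to B^{c-1}$ whose cokernel is killed by $\pi^{e+\alpha_+}$. By the theory of elementary divisors, suitable $B$-linear combinations of these $c-1$ polynomials have the form
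$$F_i=c_i+d_i\,l_i(u)+\pi^{2\alpha_-}q'_i(u),\qquad 1\leq i<c.$$
Here the $l_i$ are linear forms which are independent modulo $\mf m_B$, we have $q'_i\in(u)^2B[u]$, and
$$\val(d_i)\leq e+\alpha_+<2\alpha_-.$$
By ($*$), $d_i$ divides $c_i$. So the polynomials $F_i/d_i$ lie in $\mf i$, and they reduce to affine-linear functions with independent linear parts. They define a scheme $W'\supset W_B$ which, along its special fiber, is smooth over $B$ and of codimension $c-1$ in $\mb A^n_B$.

At a point of the special fiber of $W_B$, the ideal of $W_B$ in the regular local ring of $W'$ is a prime of height one. It is therefore principal, and the local ring of $W_B$ is a complete intersection. By flatness, so is its quotient by a uniformizer of $B$.
\end{proof}

\subsection{The scaling symmetry}
\begin{proof}[Proof of Theorem \ref{thm:perturb}]
(1) Over $V^\circ[1/\pi]\times\mb A^n$ the blow-up is an isomorphism, and this scheme is lci. Where $\pi=0$, the map $\mu$ is the projection to $V$. So the remaining points in question lie over points $y\in T$ as in Lemma \ref{lem:fibers}. At these points $W$ is lci by Theorem \ref{thm:ambient} and Lemmas \ref{lem:flat} and \ref{lem:fibers}.

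(2) The $k$-points of $W_{v,u}$ are the points $y\in T(k)$ over $v$ with $u\in W_y$. The $T_\tau$ cover $V(\pi)\subset T$. It is therefore enough to show, for each $\tau$ with $T_\tau\neq\emptyset$, that the dimension of $W_{v,u}\cap T_\tau$ does not change when one coordinate $u_i$ is multiplied by an element of $k^\times$.

Let $\Lambda$ be the solution space of those equations in $\mc E$ which are satisfied by $(w,\alpha)$. Since $w_\pi=1$, condition (B) gives an integral point $(\lambda,\gamma)\in\Lambda$ such that $\lambda_\pi=0$ and $\gamma$ is a positive multiple of the $i$-th basis vector. We regard $\lambda$ and $\gamma$ as one-parameter subgroups of the torus of $\mc T$ and of $G$. They have the following properties.
\begin{itemize}
\item By \eqref{eq:E1} and Theorem \ref{thm:ambient}, $\lambda$ preserves $T_\tau$.
\item The map $T_\tau\to\mb A^{1+n}$ is $\lambda$-invariant. Indeed, $x_{t_j}$ vanishes on $O_\tau$ if its weight is positive, and it is invariant by \eqref{eq:E2} if its weight is zero.
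\item We have $\phi_\alpha(\lambda(\theta)y)=\gamma(\theta)\cdot\phi_\alpha(y)$ for $y\in T_\tau(k)$ and $\theta\in k^\times$. Indeed, a coordinate in \eqref{eq:phi} vanishes on $O_\tau$ unless $w(m_{\beta\nu_0})=w(m_{\beta_0\nu_0})$. In the latter case $(w,\alpha)$ satisfies the corresponding equation \eqref{eq:E3}. As $\lambda_\pi=0$, the element $\lambda(\theta)$ then multiplies this coordinate by $\theta^{-\langle\omega_\beta-\omega_{\beta_0},\gamma\rangle}$.
\end{itemize}
By Lemma \ref{lem:flat}, the last property gives $W_{\lambda(\theta)y}=\gamma(\theta)W_y$. So the automorphism $\lambda(\theta)$ carries $W_{v,u}\cap T_\tau$ onto $W_{v,\gamma(\theta)u}\cap T_\tau$. Since $k$ is algebraically closed, the elements $\gamma(\theta)$ give all scalings of $u_i$.
\end{proof}

\section{The Desingularization Theorem}
\label{sec:6}
\subsection{The desingularization theorem II}
\label{sec:general}
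\begin{proof}[Proof of Theorem \ref{thm:II}]
Replace $X$ by a projective closure and blow up the complement of $U$. We may thus assume that $X$ is projective and that $X\setminus U$ is the support of an effective Cartier divisor $D$. We must find a blow-up with center supported in $D$ which is lci.

\emph{Step 1: an affine model.} Choose a very ample line bundle $L_1$ such that $L_2=L_1(D)$ is also very ample. Let $s_1,\dots,s_m$ be a family consisting of sections of $L_1$ which embed $X$ and of sections of $L_2$ which embed $X$. Write $L_{(i)}$ for the line bundle of $s_i$. Put $q=\dim X+2$, and let $a_1,\dots,a_q$ be the homogeneous coordinates of $\mb P^{q-1}$. (This extra factor will let us use sections of large degree in Step 4.)

Let $V^\circ\to X\times\mb P^{q-1}$ be the $\mb G_m^2$-torsor of trivializations of $L_1\boxtimes\mc O(1)$ and $L_2\boxtimes\mc O(1)$. On $V^\circ$, the $n=mq$ sections $\xi_{ik}=s_ia_k$ become functions, and so does the canonical section $\pi$ of $\mc O(D)=L_2\otimes L_1^{-1}$. By the Segre embedding, $(\pi,\xi):V^\circ\to\mb A^{1+n}$ is a locally closed embedding. Let $V$ be the closure of its image.

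The torus $H=\mb G_m^2\times\mb G_m^q$ acts on $V^\circ$ over $X$, with the second factor scaling the $a_k$. The functions $\pi$ and $\xi_{ik}$ are homogeneous, and $\pi$ has weight $(-1,1)$ for $\mb G_m^2$. The matrix $(\xi_{ik})$ has rank one, so $V\neq\mb A^{1+n}$. The scheme $V^\circ[1/\pi]$ is smooth over $U$. Thus Assumption \ref{ass:V} holds. Let $\alpha$, $\mf a$ and $W$ be given by Theorem \ref{thm:perturb}.

\emph{Step 2: an lci blow-up of a bundle over $X$.} Let $H$ act on the variables $u_{ik}$ so that $\pi^{\alpha_{ik}}u_{ik}$ has the same weight as $\xi_{ik}$. Then $\mu$ is equivariant, and $\mu^{-1}\mf a$ is generated by homogeneous functions. The quotient $P=(V^\circ\times\mb A^n)/\mb G_m^2$ is the total space of the vector bundle
$$\bigoplus_{i,k}L_{(i)}(-\alpha_{ik}D)\boxtimes\mc O(1)$$
on $X\times\mb P^{q-1}$. It is smooth over $X$ of relative dimension $r=q-1+n$. The ideal $\mu^{-1}\mf a$ descends to an ideal $\mf b$ on $P$ which contains a power of the ideal of the preimage of $D$. Let $\widetilde P$ be the blow-up of $P$ in $\mf b$. The preimage of $V^\circ\times\mb A^n$ in $W$ is a $\mb G_m^2$-torsor over $\widetilde P$. So $\widetilde P$ is an integral lci scheme of dimension $\dim X+r$.

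\emph{Step 3: the fiber dimensions.} Let $I$ be a set of coordinates among the $a_k$ and the $u_{ik}$ which does not contain all the $a_k$. Let $P_I\subset P$ be the locus where exactly the coordinates in $I$ vanish. It is smooth and surjective over $X$, of relative dimension $r-|I|$.

The torus $H$ acts transitively on the geometric points of $V^\circ$ which have a given image in $X$ and a given set of vanishing $a_k$. Together with Theorem \ref{thm:perturb}(2), this shows that the fibers of $\widetilde P\to P$ over all points of $P_I$ lying over a given $x\in D$ have the same dimension. Call it $\varphi_I(x)$. For $j\geq0$ put
$$Z_{I,j}=\{x\in D:\ \varphi_I(x)\geq j\}.$$
This set is closed, since $\widetilde P\to P$ is proper and $P_I\to X$ is universally open and surjective. Only finitely many of these sets are non-empty.

The preimage of $D$ in $\widetilde P$ has dimension at most $\dim X+r-1$. Its part lying over both $P_I$ and $Z_{I,j}$ has dimension at least $\dim Z_{I,j}+r-|I|+j$. Hence
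\begin{equation}
\label{eq:count}
\dim Z_{I,j}-|I|+j\leq\dim X-1.
\end{equation}

\emph{Step 4: restriction to a section.} Apply Lemma \ref{lem:general} to the closed sets $X$ and $Z_{I,j}$. We obtain a line bundle $A$ and sections
$$\bar a_k\in H^0(X,A),\qquad \bar u_{ik}\in H^0\big(X,L_{(i)}(-\alpha_{ik}D)\otimes A\big)$$
which satisfy the inequalities of that lemma. The $\bar a_k$ have no common zero, because $q>\dim X$. So these sections define a section $\iota:X\to P$, and
$$\dim\big(Z_{I,j}\cap\iota^{-1}(P_I)\big)\leq\dim Z_{I,j}-|I|.$$

Put $Y=X\times_{\iota,P}\widetilde P$, and let $Y_D$ be the preimage of $D$. Let $y\in Y_D$ lie over $x\in D$. Let $I$ be such that $\iota(x)\in P_I$, and put $j=\varphi_I(x)$. By \eqref{eq:count},
$$\delta(y)\leq\delta(x)+j\leq\dim Z_{I,j}-|I|+j\leq\dim X-1.$$
Thus $\dim Y_D\leq\dim\widetilde P-r-1$.

As $\iota$ is a section of a smooth separated morphism, $Y$ is a closed subscheme of $\widetilde P$ which is locally defined by $r$ equations. By Lemma \ref{lem:regseq}, $Y$ is lci along $Y_D$, and $Y_D$ is an effective Cartier divisor on $Y$. The complement of $Y_D$ is $U$, which is lci and is schematically dense in $Y$. Therefore $Y$ is lci and is the schematic closure of $U$ in $X\times_P\widetilde P$. This closure is the blow-up of $X$ in $\iota^{-1}\mf b$, whose zero locus is supported in $D$.
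\end{proof}

\subsection{The desingularization theorem I}
\label{sec:regular}
\begin{proof}[Proof of Theorem \ref{thm:I}]
Suppose first that $R=k$ is a field. The pair $U\subset X$ descends to a pair $U_0\subset X_0$ of quasi-projective schemes over a finitely generated subfield $k_0$. By faithful flatness $X_0$ is integral and $U_0$ is regular. Write $k_0$ as the fraction field of a domain $A_0$ of finite type over the prime field $\mb F$. Then $X_0$ is the generic fiber of an integral quasi-projective $A_0$-scheme $\mc X$.

Let $\mc U$ be the regular locus of $\mc X$ with the closure of $X_0\setminus U_0$ removed. Its generic fiber is $U_0$, and it is smooth over the perfect field $\mb F$. Apply Theorem \ref{thm:II} to $\mc U\subset\mc X$ over $\mb F$. The generic fiber of the resulting blow-up is lci, because its local rings are local rings of that blow-up. It stays lci after base change to $k$. Since blow-ups and Cartier divisors are compatible with flat base change, this gives $Y$.

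Now let $R$ be a Dedekind domain of characteristic $0$ with perfect residue fields. If $X$ is not flat over $R$, it is a scheme over a residue field, and the previous case applies. So assume that $X$ is flat, of relative dimension $d$. Let $x\in U$ lie over $\mf p$. The local ring $\mc O_{X_{\mf p},x}$ of the fiber is regular, or is the quotient of a regular local ring by one non-zero element. So its embedding dimension is at most $\dim\mc O_{X_{\mf p},x}+1$. Since $\kappa(\mf p)$ is perfect,
$$\dim_{\kappa(x)}\Omega_{X/R}\otimes\kappa(x)\leq\dim\mc O_{X_{\mf p},x}+1+\trdeg(\kappa(x)/\kappa(\mf p))=d+1.$$
Hence $U\subset\Hyp(X)$, and Theorem \ref{thm:II} applies.
\end{proof}

\appendix
\section{Compactifications, Integral Models and Principalization}
\label{sec:A}
\begin{proof}[Proof of Corollary \ref{cor}]
For (1), apply Theorem \ref{thm:I} to a projective closure.

For (2), a flat projective model exists, by taking a schematic closure in projective space over $R$. Any such model is integral. Apply Theorem \ref{thm:II} to its smooth locus, or Theorem \ref{thm:I} to its regular locus; both contain the generic fiber. The resulting scheme $Y$ is integral and dominates $\Spec R$, so it is flat. Its closed fibers are Cartier divisors on an lci scheme, so they are lci.

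For (3), apply Theorem \ref{thm:II} to the blow-up of $S$ in $\mc I$, with $U=S\setminus V(\mc I)$.
\end{proof}

\section{Desingularization of Quasi-smooth Derived Schemes}
\label{sec:B}
Here derived schemes are modelled on simplicial commutative rings. As in \cite[Section 4]{Zhao}, following \cite{KR}, the derived blow-up of $X'$ along $E$ classifies strict virtual Cartier divisors over $(E,X')$. Such an object is a virtual Cartier divisor $D$ on an $X'$-scheme $T$, with a compatible map $D\to E$. The square of truncations must be Cartesian, and $C_{E/X'}|_D\to C_{D/T}$ must be surjective on $\pi_0$.

\begin{proof}[Proof of Theorem \ref{thm:derived}]
Apply Corollary \ref{cor}(3) to the ideal of $\pi_0X$ in $S\times\mb A^1$. We obtain $\sigma:S'\to S\times\mb A^1$ such that $E$ is an effective Cartier divisor on the lci scheme $S'$. This proves (1).

Locally on $S'$, the derived scheme $X'$ is the derived zero locus of $r+1$ functions \cite[Proposition 2.3.8]{KR}. These functions generate the ideal $(f)$ of $E$. After an invertible linear change they are $(f,0,\dots,0)$, so $X'$ is locally the derived zero locus of $r$ zero functions on $E$. It follows that $Q=\pi_1\mc O_{X'}$ is a vector bundle of rank $r$ on $E$, that the natural maps $\wedge^iQ\to\pi_i\mc O_{X'}$ are isomorphisms, and that $C_{E/X'}=Q[1]$.

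Let $D\subset T$ be a strict virtual Cartier divisor over $(E,X')$. Since $\pi_0C_{E/X'}=0$ and $C_{D/T}$ is a line bundle, $D$ is empty. Since $E=\pi_0X'$, we have $\pi_0D=\pi_0T$, so $T$ is empty too. This proves (2).

The scheme $S\times\mb A^1$ is regular, so $R\sigma_*\mc O_{S'}$ is perfect, and restriction to $S\times\{1\}$ is an isomorphism $K_0(S\times\mb A^1)\to K_0(S)$. The center of $\sigma$ is supported in $S\times\{0\}$, so $\sigma$ is an isomorphism near $S\times\{1\}$. Hence $[R\sigma_*\mc O_{S'}]=1$ in $K_0(S\times\mb A^1)$. Pulling back to $X$ and using derived base change, we obtain
\[
[\mc O_X]=p_*[\mc O_{X'}]=p_*\sum_{i=0}^r(-1)^i[\wedge^iQ].\qedhere
\]
\end{proof}

\begin{thebibliography}{99}
\bibitem{Annala} T. Annala, \emph{Algebraic Spivak's theorem and applications}, arXiv:2101.04162.
\bibitem{BLR} S. Bosch, W. L\"utkebohmert and M. Raynaud, \emph{N\'eron models}, Springer, 1990.
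\bibitem{Ces} K. \v{C}esnavi\v{c}ius, \emph{Macaulayfication of Noetherian schemes}, Duke Math. J. 170 (2021), 1419--1455.
\bibitem{Cohen} P. J. Cohen, \emph{Decision procedures for real and $p$-adic fields}, Comm. Pure Appl. Math. 22 (1969), 131--151.
\bibitem{Collins} G. E. Collins, \emph{Quantifier elimination for real closed fields by cylindrical algebraic decomposition}, Lecture Notes in Comput. Sci. 33, Springer, 1975, 134--183.
\bibitem{CP} V. Cossart and O. Piltant, \emph{Resolution of singularities of arithmetical threefolds}, J. Algebra 529 (2019), 268--535.
\bibitem{CLS} D. Cox, J. Little and H. Schenck, \emph{Toric varieties}, Amer. Math. Soc., 2011.
\bibitem{dJ} A. J. de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES 83 (1996), 51--93.
\bibitem{Faltings} G. Faltings, \emph{\"Uber Macaulayfizierung}, Math. Ann. 238 (1978), 175--192.
\bibitem{GLL} O. Gabber, Q. Liu and D. Lorenzini, \emph{Hypersurfaces in projective schemes and a moving lemma}, Duke Math. J. 164 (2015), 1187--1270.
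\bibitem{Hironaka} H. Hironaka, \emph{Resolution of singularities of an algebraic variety over a field of characteristic zero I, II}, Ann. of Math. 79 (1964), 109--203, 205--326.
\bibitem{Hu} Y. Hu, \emph{Introduction to universal equations and characteristic-free resolution}, arXiv:2608.10272.
\bibitem{Kawasaki} T. Kawasaki, \emph{On Macaulayfication of Noetherian schemes}, Trans. Amer. Math. Soc. 352 (2000), 2517--2552.
\bibitem{KR} A. A. Khan and D. Rydh, \emph{Virtual Cartier divisors and blow-ups}, arXiv:1802.05702.
\bibitem{Kleiman} S. L. Kleiman, \emph{The transversality of a general translate}, Compositio Math. 28 (1974), 287--297.
\bibitem{LQ} M. Luxton and Z. Qu, \emph{On tropical compactifications}, arXiv:0902.2009.
\bibitem{MacBrough} E. MacBrough, \emph{Normal Macaulayfication}, arXiv:2611.35647.
\bibitem{MacLane} S. MacLane, \emph{A construction for absolute values in polynomial rings}, Trans. Amer. Math. Soc. 40 (1936), 363--395.
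\bibitem{Nitsure} N. Nitsure, \emph{Construction of Hilbert and Quot schemes}, in: Fundamental algebraic geometry, Amer. Math. Soc., 2005, 105--137.
\bibitem{PS} A. Perry and S. Schreieder, \emph{Resolution of singularities in large characteristic}, in: Report on the first Jane Street Math+AI Workshop, arXiv:2612.50916.
\bibitem{Popescu} D. Popescu, \emph{Valuation rings as limits of complete intersection rings}, arXiv:2004.11004.
\bibitem{RG} M. Raynaud and L. Gruson, \emph{Crit\`eres de platitude et de projectivit\'e}, Invent. Math. 13 (1971), 1--89.
\bibitem{Stacks} The Stacks Project Authors, \emph{The Stacks Project}, \url{https://stacks.math.columbia.edu}.
\bibitem{Teissier} B. Teissier, \emph{Valuations, deformations, and toric geometry}, arXiv:math/0303200.
\bibitem{Tevelev} J. Tevelev, \emph{Compactifications of subvarieties of tori}, Amer. J. Math. 129 (2007), 1087--1104.
\bibitem{Tian} C. Tian, \emph{Resolution of singularities in positive characteristic: Frobenius--Hasse towers and exceptional-history descent}, arXiv:2608.20066.
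\bibitem{Zhao} Y. Zhao, \emph{A generalized vanishing theorem for blow-ups of quasi-smooth stacks}, arXiv preprint, June 2023.
\end{thebibliography}
\end{document}
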